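# Optimal Parameterized Approximation Ratios for All Boolean MinCSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In MinCSP(Γ), one is given constraints over a fixed finite language Γ and seeks an assignment violating as few of them as possible. We take the number k of violated constraints as the parameter. Over the Boolean domain, it is known which languages admit an exact FPT algorithm [Kim, Kratsch, Pilipczuk & Wahlström, SODA-2023] and which admit an FPT-approximation within some constant [Bonnet, Egri, Lin & Marx]. These dichotomies leave the best constant undetermined.

We determine it for every language. To each nontrivial approximable Γ we attach an explicit rational number ρ(Γ), and we give a deterministic FPT-approximation with ratio ρ(Γ). Under ETH, no smaller ratio is possible. The optimum need not be an integer: the values below 2 that occur are precisely 1, 4/3, 3/2, 8/5, …, that is, 2 − 2/j for j ≥ 2.

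Our algorithm resembles the approach of Dabrowski, Jonsson, Ordyniak, Osipov and Wahlström to linear equations over rings, which turns each constraint into a bundle of edges in a cut problem and pays for taking the bundles apart. We identify how far a bundle must be taken apart, and prove a matching lower bound by iterating their nested-path gadget.

## 1 Introduction

This section first recalls what is known about solving Boolean MinCSPs exactly and approximately. It then states the classification and sketches the two halves of the proof.

**CSP background.** A *Boolean language* Γ is a finite set of nonempty relations over {0,1}. An instance of MinCSP(Γ) is a multiset of constraints over Γ together with an integer k. The *cost* of an assignment is the number of constraints it violates. Minimum st-Cut, Edge Bipartization, Almost 2-SAT and d-Hitting Set are all of this form.

A language is *trivial* if one constant assignment satisfies all its relations, and *bijunctive* if its relations have 2-CNF definitions. It is *IHS-B−* if they can be defined by implications, positive unit clauses and negative clauses. The dual class is IHS-B+, and *IHS-B* means either of the two. Exchanging 0 and 1 does not change the problem, so we always take an IHS-B language to be IHS-B−.

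Bonnet, Egri, Lin and Marx [1] proved, assuming FPT ≠ W[1], that a nontrivial language has a constant-factor FPT-approximation exactly when it is bijunctive or IHS-B. Kim, Kratsch, Pilipczuk and Wahlström [8] divided these languages into FPT and W[1]-hard cases. It remains to find the best ratio in the W[1]-hard cases.

**Approximation background.** The basic hard case is Paired Min Cut [10], where prescribed pairs of edges can be cut at unit cost. Separating the pairs gives ratio 2. In their study of equations over finite rings, Dabrowski et al. [2] showed that 2 − ε is impossible under the Exponential-Time Hypothesis (ETH). They later obtained the bound ℓ − ε for bundles of ℓ edges, and the optimal ratio for two-variable equations modulo any integer [3].

These are the closest earlier results that we know of. They concern bundles whose parts are independent. The parts of a general relation interact, and the optimal ratio turns out to depend on interactions between different relations as well.

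**Summary of results.** An *arc* of a relation R is a pair of literals (u,v) such that (¬u ∨ v) is a two-literal prime implicate of R. Its *mirror* is the arc (¬v,¬u). An arc is *positive* if neither literal is negated. A tuple gives (u,v) *state 1* if it makes both literals true, and *state 0* if it makes both false.

For a nonempty set A of arcs, a vector σ ∈ {0,1}^A is *realizable* if some tuple of R gives every a ∈ A the state $\sigma_a$. Put

$$S(A)=\{\sigma : \sigma \text{ and its complement } \bar\sigma \text{ are both realizable}\}.$$

We call A *sliding* if S(A) ≠ ∅. Two arcs a, b of a sliding set are *parallel* if $\sigma_a=\sigma_b$ for all σ ∈ S(A), and *opposite* if $\sigma_a\ne\sigma_b$ for all σ ∈ S(A). The equivalence classes of "parallel" are *strands*, and those of "parallel or opposite" are *tracks*. Thus a track consists of one or two strands. The *profile* of A is the pair

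$$\alpha(A)=\text{number of strands containing a positive arc},\qquad \gamma(A)=\text{number of tracks}.$$

Let Π(Γ) be the convex hull of (1,1) and the profiles of all sliding sets of all relations of Γ. Define ρ(Γ) as follows, with maxima taken over (α,γ) ∈ Π(Γ).

| Type | Γ is | ρ(Γ) |
|---|---|---|
| B | bijunctive, not IHS-B | max γ |
| I | IHS-B, not bijunctive | max α |
| BI | bijunctive and IHS-B | max min(α,γ) |

> **Theorem 1.** Let Γ be a nontrivial language that is bijunctive or IHS-B.
>
> 1. MinCSP(Γ) has a deterministic factor-ρ(Γ) FPT-approximation running in time $2^{O(k^5\log k)}n^{O(1)}$.
> 2. Assuming the Parameterized Inapproximability Hypothesis, which follows from ETH, it has no factor-c FPT-approximation with 1 ≤ c < ρ(Γ).

Together with [1], this covers every Boolean language.

**Corollary 2.** *The values of ρ(Γ) below 2 are exactly the numbers 2 − 2/j for integers j ≥ 2.*

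For example, consider the Coupled Min-Cut relation (a=b) ∧ (c=d) ∧ (¬a ∨ ¬c) and the relation (¬a ∨ ¬b) ∧ (¬c ∨ ¬d). With unit clauses, either one alone gives an FPT problem. With both present, the optimal ratio is 4/3.

**FPT approximation algorithm.** We use the following scheme, which resembles that of [2]. Normalize the instance around a known assignment, and represent each constraint by a bundle of edges. A solution then becomes a cut, outside which variables keep their default values. Solve the cut problem with the bundles taken apart.

Splitting bundles into single edges loses too much. We use flow augmentation [7] to place the unknown cut edges on known paths. After discarding some candidates, any two remaining bundles compare along these paths according to a vector in S(A). The arcs of one track therefore order the candidates in the same way, up to reversal.

This permits two roundings. One keeps each track together and solves a 2-SAT formula. The other keeps only strands together and moves the cut towards the source. It pays nothing for negative clauses, since a violated negative clause lets us branch and make progress. For type BI we run both on the same data.

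Ordering bundles along flow paths, and branching at a closest cut in the IHS-B case, are ideas from the exact algorithms of [8]. The view of the remaining task as a CSP with few variables and large domains appears in [6].

**Lower bounds.** The gadget of [2] encodes a choice by a path and replaces each edge by parallel paths that encode a second choice. We repeat this to constant depth, once in each of two opposite orders. An assignment then describes two strategies for answering sequences of Label Cover questions.

Where the strategies agree, the assignment pays once per track. Where they disagree, it pays once per strand containing a positive arc. All relations are tested on the same distribution of question sequences, so the assignment cannot use a different tradeoff for each relation. This is the source of the convex hull in the definition of ρ.

**Roadmap.** Section 2 lists the results we use, and Section 3 discusses profiles. The two parts of Theorem 1 are proved in Sections 4 and 5. Section 6 poses some further questions.

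## 2 Preliminaries

Throughout, Γ is fixed, r is its maximum arity and n is the input size. Hidden constants may depend on Γ. A *crisp* constraint is one that may not be violated.

### 2.1 Boolean Relations

A *prime implicate* of R is an inclusion-minimal non-tautological clause implied by R. Every relation is the conjunction of its prime implicates, which we simply call its *clauses*. They can be derived by resolution from any CNF definition. Hence the clauses of a bijunctive relation have at most two literals, and those of an IHS-B relation are implications, positive units or negative clauses. IHS-B relations are closed under coordinatewise conjunction.

### 2.2 Flow Augmentation

Let G be a directed multigraph. An st-cut Y ⊆ E(G) is a *star cut* if, in G − Y, the vertex s reaches the tail but not the head of every edge of Y.

**Theorem 3** ([7, Theorem 3.2]). *Given G, s, t and p, one can list in time $2^{O(p^4\log p)}n^{O(1)}$ at most $2^{O(p^4\log p)}(\log n)^{O(p^3)}$ pairs $(G',\mathcal P)$, where G′ is G with edges added and $\mathcal P$ is a family of st-paths in G′. For every star cut Y of G with |Y| ≤ p, some listed pair has the following properties.*

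1. *The vertex s reaches the same vertices in G′ − Y as in G − Y.*
2. *Each $P\in\mathcal P$ contains exactly one edge $y_P$ of Y, and these edges are distinct.*
3. *The set $Y^*=\{y_P : P\in\mathcal P\}$ is an st-cut of G′. It consists of the edges of Y whose heads reach t in G′ − Y.*

We also use colour coding in the following form [7, Section 2.2]. For a set of size n, one can list $2^{O(k\log k)}\log n$ colourings with k+1 colours, in time $2^{O(k\log k)}n^{O(1)}$, so that every colouring of at most k elements extends to a listed one.

### 2.3 Approximation

A *factor-c FPT-approximation* runs in time $f(k)n^{O(1)}$ for a computable f. It returns an assignment of cost at most ck whenever one of cost at most k exists.

We use the *Parameterized Inapproximability Hypothesis* (PIH) [9] in this form: for some ε > 0, no FPT algorithm distinguishes satisfiable binary CSP instances from those in which every assignment violates at least an ε-fraction of the constraints. The parameter is the number of variables and constraints, and the alphabet is part of the input. ETH implies PIH [5].

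A *Label Cover* instance consists of a simple bipartite graph $(V_1,V_2,E)$, an alphabet Σ and maps $\pi_e:\Sigma\to\Sigma$ for e ∈ E. A labelling λ satisfies e = (p,q), where p ∈ V₁, if $\pi_e(\lambda(p))=\lambda(q)$. The *value* is the largest fraction of edges that a labelling satisfies.

**Theorem 4** (see [11]). *Assume PIH. For every δ > 0, no algorithm that is FPT in |E| distinguishes Label Cover instances of value 1 from those of value at most δ.*

This follows by forming the constraint–variable game and repeating it a constant number of times. Rao's parallel repetition bound for projection games [11] does not depend on the alphabet size.

## 3 Arcs in Relations

We first record two basic facts and then compute some profiles.

**Lemma 5.** *Let A be a sliding set.*

1. *Arcs of A that share a coordinate lie in one track. If both are positive, they lie in one strand.*
2. *Replacing an arc with two negated literals by its mirror keeps A sliding, preserves γ(A) and does not decrease α(A).*

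*Proof.* The state of an arc determines, and is determined by, the value of either of its coordinates. For a positive arc the state equals that value. This gives (1). An arc and its mirror always have complementary states, so the replacement only flips one coordinate of S(A), or removes a redundant one. This gives (2). ∎

The *Gaifman graph* of R joins two coordinates when the projection of R onto them is not all of {0,1}². For type B, the next proposition expresses ρ through these graphs.

**Proposition 6.** *Let Γ be bijunctive, and let ν be the largest size of an induced matching in the Gaifman graph of one of its relations. Then the maximum of γ over Π(Γ) is max(1,ν).*

*Proof.* Two arcs in different tracks take all four combinations of states. One arc from each track therefore yields an induced matching.

Conversely, take an induced matching of size ν ≥ 2. Its coordinates are nonconstant, because a constant coordinate is adjacent to all others. Each matching edge thus gives an arc that takes both states. A projection of a bijunctive relation is determined by its binary projections, so the projection onto the matched coordinates is a product of ν binary relations. These ν arcs form a set A with S(A) = {0,1}^A. ∎

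**Example 7.** Let $\Gamma_m$ consist of the two unit clauses, the Coupled Min-Cut relation {0000, 1100, 0011}, and $\bigwedge_{i=1}^m(\neg x_i\lor\neg y_i)$. This language has type BI.

Every sliding set of the Coupled Min-Cut relation has one track, and {(a,b),(c,d)} has profile (2,1). The last relation has profiles (0,1), …, (0,m). The segment from (2,1) to (0,m) crosses the diagonal at 2m/(m+1), so $\rho(\Gamma_m)=2-2/(m+1)$.

Adding a negative 3-clause gives type I and ratio 2. Adding x ≠ y instead gives type B and ratio m.

*Proof of Corollary 2.* Example 7 realizes all the listed values. Conversely, suppose 1 < ρ(Γ) < 2. Types B and I give integers, so Γ has type BI. No profile has both entries at least 2, and α ≤ 2γ always holds. Every profile is therefore (2,1), (0,m) or (1,m) for some m ≥ 1. The maximum is attained where a segment from (2,1) to (0,m) or (1,m) crosses the diagonal. Its value is 2 − 2/(m+1) or 2 − 2/(2m). ∎

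## 4 Approximation Algorithm

This section proves Theorem 1(1). To *guess* an object means to branch over all its possibilities. We analyse the branch in which every guess is correct. A branch is abandoned if one of its steps fails, and the algorithm returns the cheapest assignment found.

### 4.1 The Implication Graph

Introduce a new variable s, put t = ¬s, and rewrite every unit clause (ℓ) as (¬s ∨ ℓ). Assignments and tuples are extended by s = 1, with the single exception of η below. We now count the arcs of rewritten unit clauses as arcs too. Since s is constant, they lie in no sliding set. A clause is *short* if it has two literals and *long* otherwise. Long clauses are negative and occur only in type I.

A *prepared instance* consists of an instance of MinCSP(Γ), some crisp unit clauses, and a *reference assignment* η that has η(s) = 0 and satisfies all short clauses. If Γ is IHS-B, we take η to be identically 0. For type B, Section 4.4 supplies η.

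The graph G has the literals as vertices. Each occurrence of a short clause (¬u ∨ v) contributes its own two edges (u,v) and (¬v,¬u), which are mirrors of each other. For a constraint e and an arc a of its relation, a(e) denotes the corresponding edge. These edges form the *bundle* of e. For a set F of clause occurrences, G − F omits both edges of each. The following fact is standard in work on Almost 2-SAT (cf. [12]).

**Lemma 8.** *Let U be the set reachable from s in G − F, and suppose t ∉ U. Then U contains no complementary literals. The assignment η[U], which makes U true and agrees with η on all other variables, satisfies every short clause outside F.*

*Proof.* If ℓ, ¬ℓ ∈ U, the mirror image of a path from s to ¬ℓ leads from ℓ to t, a contradiction. Now let (¬u ∨ v) ∉ F. If u ∈ U then v ∈ U, and if ¬v ∈ U then ¬u ∈ U. So either U contains a literal of the clause, or both its variables keep their values under η. ∎

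Suppose some assignment of cost at most k satisfies the crisp clauses. Among all such assignments, fix a *target* φ at minimum Hamming distance from η. We use the following notation:

- Z is the set of constraints violated by φ;
- F is the set of short clauses violated by φ;
- U is the set of literals reachable from s in G − F;
- Y is the set of edges of G leaving U.

All literals of U are true under φ. Every edge of Y comes from F, and so has a false head. Thus Y is a star cut, and |Y| ≤ bk, where b is the largest bundle size.

**Lemma 9.**

1. *Every literal that is true under φ and false under η belongs to U.*
2. *If an edge and its mirror both lie in Y, then both their heads reach t in G − Y.*

*Proof.* (1) By Lemma 8, η[U] satisfies every short clause that φ satisfies. If there are long clauses, then η = 0 and η[U] ≤ φ, so the same holds for them. Moreover, η[U] differs from η only where φ does. The choice of φ gives φ = η[U].

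(2) If (u,v) ∈ Y, then s reaches u in G − F. Taking mirror images, ¬u reaches t in G − F and hence in G − Y. Apply this to both edges. ∎

### 4.2 Ordering the Bundles

Apply Theorem 3 with p = bk and guess a pair $(G',\mathcal P)$ that works for Y. On each path P, the vertices before $y_P$ lie in U. Those after $y_P$ lie outside U, since otherwise P would have to leave U a second time. By Lemma 9(2),

$$\text{if an edge and its mirror both lie in } Y,\text{ then both lie in } Y^*. \tag{1}$$

Let $e_1,\dots,e_q\in Z$ be the constraints whose bundles meet $Y^*$. Let $R_g$ be the relation of $e_g$, and put $A_g=\{a : a(e_g)\in Y^*\}$. For $a\in A_g$, let $P_{g,a}$ be the path containing $a(e_g)$. Each path of $\mathcal P$ receives exactly one such name.

We guess q, the relations $R_g$, the sets $A_g$, the paths $P_{g,a}$, and the tuple that η assigns to the scope of each $e_g$. There are $2^{O(k\log k)}$ possibilities. The constraints $e_g$ themselves remain unknown. For fixed g, write $e'<_a e$ if a(e′) precedes a(e) on $P_{g,a}$. Square brackets around a statement denote its truth value.

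**Lemma 10.** *Given a set K ⊆ Z, a further guess among $2^{O(k\log k)}\log n$ possibilities yields sets $C_g\ni e_g$ of constraints with relation $R_g$ such that:*

1. *a(e) lies on $P_{g,a}$ for all $e\in C_g$ and $a\in A_g$;*
2. *$C_g=\{e_g\}$ whenever $e_g\in K$;*
3. *for all distinct $e,e'\in C_g$, the vector $([e'<_a e])_{a\in A_g}$ belongs to $S(A_g)$.*

*Proof.* Guess a colouring of the constraints that gives each $e_g$ colour g and the rest of Z colour 0. Initially, let $C_g$ consist of the constraints of colour g that have relation $R_g$, have the guessed tuple under η, and satisfy property 1. If a member of K has colour g, keep only that member. Then $e_g\in C_g$, and φ satisfies every other member of $C_g$. We apply two filters, each to all current members simultaneously.

*First filter.* Discard e if there are $e'\in C_g$ and mirror arcs $a,\bar a\in A_g$ with $e'<_a e$ and $e'<_{\bar a}e$. The constraint $e_g$ survives, since otherwise the endpoints of a(e′) and their negations would all lie in U. Among the survivors, mirror arcs of $A_g$ induce reverse orders.

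We claim that for every survivor $e'\ne e_g$ and every $a=(u,v)\in A_g$,

$$\varphi \text{ gives } a(e') \text{ the state } [e'<_a e_g]. \tag{2}$$

If $e'<_a e_g$, both endpoints of a(e′) lie in U and are true. Otherwise both lie outside U. The values of u and v under η are the same for all members of $C_g$, and we distinguish two cases.

- Suppose η makes v false. It then makes u false too, because it satisfies the clause. By Lemma 9(1), both endpoints of a(e′) are false under φ.
- Suppose η makes v true. At $e_g$, the literal ¬v is true under φ and false under η, so it lies in U, while ¬u does not. Hence $\bar a(e_g)\in Y$, and (1) gives $\bar a\in A_g$. The first filter now ensures $e'<_{\bar a}e_g$. So both endpoints of $\bar a(e')$ are true, and those of a(e′) are false.

This proves (2).

*Second filter.* Discard e if, for some $e'\ne e$ in $C_g$, the vector $([e'<_a e])_{a\in A_g}$ is not realizable. The constraint $e_g$ survives by (2), because φ satisfies e′. For two survivors, exchanging their roles complements the vector. Both vectors are realizable, which gives property 3. ∎

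If $|C_g|\ge2$, then $A_g$ is sliding. Its parallel arcs induce the same order on $C_g$, and its opposite arcs induce reverse orders. Let $(\alpha_g,\gamma_g)$ be its profile. If $|C_g|=1$, regard all of $A_g$ as one strand and one track, and put $(\alpha_g,\gamma_g)=(1,1)$. Define

$$(\alpha^*,\gamma^*)=\sum_{g=1}^q(\alpha_g,\gamma_g)+(|Z|-q)\,(1,1).$$

This is |Z| times a point of Π(Γ). Consequently,

$$\gamma^*\le\rho k \ \text{ (type B)},\qquad \alpha^*\le\rho k\ \text{ (type I)},\qquad \min(\alpha^*,\gamma^*)\le\rho k\ \text{ (type BI)}. \tag{3}$$

### 4.3 Two Roundings

A *selection* z chooses an edge $z_P$ on each $P\in\mathcal P$, dividing the vertices of P into a *prefix* and a *suffix*. Let Q(z) be the set reachable in $G-E(\mathcal P)$ from s and the prefixes. Call z *closed* if Q(z) meets no suffix.

The selection $y=(y_P)$ is closed, since otherwise G′ would contain an st-walk avoiding $Y^*$. Every closed selection z has two properties.

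- We have t ∉ Q(z). Indeed, t lies in every suffix, and if $\mathcal P$ is empty then s does not reach t at all.
- Every edge of G leaving Q(z) is selected. Such an edge lies on some P, its tail is not in the suffix of P, and its head is not in the prefix.

Partition each $A_g$ into *blocks*, using either its tracks or its strands. Choosing a constraint $f_B\in C_g$ for each block $B\subseteq A_g$ determines a selection: for a ∈ B, select $a(f_B)$ on $P_{g,a}$. The selection y arises by taking $f_B=e_g$.

We encode the closed selections of this form by a formula. For each block B, order $C_g$ according to one arc of B. Represent $f_B$ by the Boolean variables $[f_B\ge e]$ for $e\in C_g$, linked by a chain of implications, with the variable of the least element set to true.

For a ∈ B, consider the statement "x is in the prefix of $P_{g,a}$". It is a constant, one of these variables, or the negation of one. Negation is needed only when $<_a$ reverses the order chosen for B. Closedness says that, whenever x ∈ P reaches x′ ∈ P′ in $G-E(\mathcal P)$, possibly by a path of length zero,

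$$x \text{ is in the prefix of } P\ \Longrightarrow\ x' \text{ is in the prefix of } P'.$$

We obtain a satisfiable 2-CNF formula of polynomial size.

**Lemma 11.** *If Γ is bijunctive, one can compute in polynomial time an assignment of cost at most $\gamma^*$ that satisfies the crisp clauses.*

*Proof.* Use tracks as blocks and solve the formula. The selected edges form an st-cut of G and belong to at most $\sum_g\gamma_g$ constraints. Apply Lemma 8 to the clauses of these edges. ∎

**Lemma 12.** *If Γ is IHS-B, one can compute in polynomial time either an assignment of cost at most $\alpha^*$, or a list of at most r+1 updates. An update adds a constraint to K or a crisp unit clause to the instance. At least one listed update keeps φ a target, preserves K ⊆ Z, and increases |K| + |Y|.*

*Proof.* Use strands as blocks. No negation is needed, so the formula consists of implications and unit clauses. Compute its least solution, and let z be the resulting selection. Each prefix of z is contained in the corresponding prefix of y, so Q(z) ⊆ Q(y).

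Let ψ set to 1 exactly the variables reachable from s along unselected positive edges. All of them lie in Q(z). If ψ violates an implication or a positive unit clause, then the positive edge of that clause is selected.

Suppose that every negative clause of a constraint violated by ψ belongs to a member of K, or is satisfied by ψ. Then each violated constraint is a member of K or is $f_B$ for a block B containing a positive arc. By Lemma 10(2), there are at most $\sum_g\alpha_g+|Z|-q=\alpha^*$ such constraints. We return ψ.

Otherwise ψ violates a negative clause D of a constraint e ∉ K. List the update "add e to K" and, for each variable x ≠ s of D, the update "add the crisp clause ¬x". If φ violates D, the first update works.

If φ satisfies D, choose x in D with φ(x) = 0. Adding ¬x keeps φ a target. Since ψ(x) = 1, we have x ∈ Q(y) ∖ U, so $G-E(\mathcal P)$ contains a path from U to x. Let (u,v) be its last edge with tail in U. This edge lies in $Y\setminus Y^*$. By (1), its mirror (¬v,¬u) is not in Y.

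In an IHS-B instance, no edge leads from a negated literal to an unnegated one. The subpath from v to x therefore consists of unnegated literals outside U. They are false under φ by Lemma 9(1), so no edge of the subpath comes from F.

The new clause supplies the edge (s,¬x), and the mirror image of the subpath continues from ¬x to ¬v. Thus ¬v enters U. Since ¬u is false under φ, the edge (¬v,¬u) enters Y. No edge leaves Y, because U only gains true literals. ∎

### 4.4 Branching and Iterative Compression

*Proof of Theorem 1(1).* Suppose first that Γ is IHS-B. Start with η = 0, K = ∅ and no crisp clauses. In each round, make the guesses of Section 4.2 and apply Lemma 12. If it returns updates, guess a correct one and begin a new round. Since |K| + |Y| ≤ (b+1)k, we may stop every branch after (b+1)k + 1 rounds.

The last round of the correct branch gives cost at most $\alpha^*$. For type BI, also apply Lemma 11 in that round, with the same sets $C_g$, and keep the cheaper assignment. By (3), the cost is at most ρk.

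For type B we use iterative compression [13]. Insert the constraints one at a time, maintaining an assignment of cost at most ρk. After an insertion, this assignment violates a set X of at most ρk + 1 constraints. Guess the values of an optimal assignment on the variables of X, and let k′ be the number of constraints of X that these values violate.

Remove X, fix the guessed values by crisp unit clauses, and lower the budget to k − k′. The maintained assignment, extended by s = 0, is a reference assignment. Lemma 11 and (3) now give total cost at most k′ + ρ(k − k′) ≤ ρk.

In either case, each search tree has O(k) rounds and at most $2^{O(k^4\log k)}(\log n)^{O(k^3)}$ branches per round. The running time follows from the bound $(\log n)^m\le 2^{O(m\log m)}n$. ∎

## 5 Lower Bounds

We now prove Theorem 1(2). Write ρ = ρ(Γ) and fix 1 ≤ c < ρ. Choose an integer L ≥ 1 and δ > 0 so that ξ = δ + 1/(L+1) satisfies

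$$(1-\sqrt\xi)\,\rho-r^2\xi>c. \tag{4}$$

We reduce from the problem of Theorem 4 with this δ.

The maximum defining ρ is attained at a rational convex combination. Since ρ > 1, the point (1,1) can be omitted from it. Hence there is a finite list $\mathcal L$ of pairs (R,A), with R ∈ Γ and A a sliding set of R, whose average profile $(\bar\alpha,\bar\gamma)$ satisfies

$$\bar\gamma\ge\rho \ \text{ if Γ is bijunctive},\qquad \bar\alpha\ge\rho\ \text{ if Γ is IHS-B}. \tag{5}$$

Repetitions are allowed in the list. If Γ is IHS-B, Lemma 5(2) lets us assume that every arc in these sets is positive or has the form $(x_i,\neg x_j)$. We call arcs of the latter form *negative*. Let M be the largest size of S(A) over the list.

### 5.1 Crisp Constraints

A constraint is made crisp by repeating it ⌈ρk⌉ + 1 times, where k is defined in Section 5.3.

*Constants.* Introduce variables named **0** and **1**. For every tuple of every R ∈ Γ, impose a crisp R-constraint on that tuple, reading its entries as these variables. As Γ is nontrivial, the two variables must receive different values. If their values are swapped, then every relation of Γ is closed under complementation, and we may complement the whole assignment without changing its cost. We therefore treat them as constants.

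*Disequality in type B.* Since Γ is neither IHS-B− nor IHS-B+, it has prime implicates of both forms (x ∨ y) and (¬x ∨ ¬y). By primality, both corresponding binary projections contain 01 and 10. Their conjunction is x ≠ y.

*Negative 3-clauses in type I.* Some relation has a negative prime implicate on d ≥ 3 coordinates. Its projection onto them contains all tuples with exactly one zero. By closure under conjunction, it contains every tuple except the all-ones tuple. Fixing d − 3 coordinates to **1** gives (¬x ∨ ¬y ∨ ¬z).

Projections are implemented with fresh variables, so these relations are available as crisp constraints.

### 5.2 Ladders and Scripts

We use a version of the multilayered construction of Dinur, Guruswami, Khot and Regev [4]. A sequence of Label Cover edges $(p_1,q_1),\dots,(p_L,q_L)$ defines a *ladder* of *questions*

$$X_i=(q_1,\dots,q_i,p_{i+1},\dots,p_L),\qquad 0\le i\le L.$$

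An *answer* is an element of $\Sigma^L$. For i < j, an answer to $X_i$ determines one *compatible* answer to $X_j$, obtained by applying the edge projections in coordinates i+1, …, j. A *solution* of the ladder is an answer to $X_0$ together with the compatible answers to $X_1,\dots,X_L$. Any two answers in a solution are compatible.

**Lemma 13.** *Suppose the Label Cover instance has value at most δ, and let f, f′ map questions to answers. Choose a ladder and indices i, j ∈ {0,…,L} uniformly and independently. With probability at most ξ, either i = j or $f(X_i)$ and $f'(X_j)$ are compatible.*

*Proof.* We have i = j with probability 1/(L+1). Otherwise fix i and j, say with i < j, and fix all edges except the j-th. The j-th coordinate of $f(X_i)$ now depends only on $p_j$, and that of $f'(X_j)$ only on $q_j$. They define a labelling, and compatibility requires it to satisfy the random edge $(p_j,q_j)$. ∎

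A *script* is a concatenation of M ladders, each with its L+1 questions listed in some order. A *candidate* for a script is a choice of one solution for each of its ladders. Scripts that differ only in the orders within ladders have the same candidates.

A *history* is a sequence of at most M(L+1) question–answer pairs. A script w and a candidate C determine a history h(w,C). For fixed w, distinct candidates give distinct histories.

### 5.3 The Reduction

**Networks.** Fix a linear order $<_1$ on answers, and let $<_0$ be its reverse. For each *sign* κ ∈ {0,1} and each history h, we define variables $\mathrm{in}_\kappa(h)$ and $\mathrm{out}_\kappa(h)$. For the empty history they are **1** and **0**, respectively.

Let h be a history of less than maximum length, let X be a question, and list the answers as $b_1<_\kappa\dots<_\kappa b_N$. Put

$$\mathrm{in}_\kappa(h,X,b_1)=\mathrm{in}_\kappa(h),\qquad \mathrm{out}_\kappa(h,X,b_N)=\mathrm{out}_\kappa(h),$$

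and let $\mathrm{out}_\kappa(h,X,b_i)=\mathrm{in}_\kappa(h,X,b_{i+1})$ be a fresh variable for each i < N. Thus questions are composed in parallel and answers in series, as in the two-level gadget of [2].

Finally, suppose that the questions of h form a script w, but h is not h(w,C) for any candidate C. Then identify $\mathrm{in}_\kappa(h)$ with $\mathrm{out}_\kappa(h)$, for both signs.

**Representatives.** For each $(R,A)\in\mathcal L$, fix σ ∈ S(A) and a sequence $\tau^1,\dots,\tau^M$ that lists all of S(A), possibly with repetitions. Choose *representative* arcs as follows.

- In type B, choose one arc from each track. Call these *direct*.
- In types I and BI, choose one positive arc from each strand that has one, and call these *direct*. Also choose one negative arc from each track with no positive arc, and call these *indirect*.

By Lemma 5(1), distinct representatives use disjoint coordinates.

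**Tests.** A *seed* is a sequence of M ladders with two orderings of each, called the first and the second. For each entry (R,A) of $\mathcal L$ and each seed, we create a *test*.

In this test, an arc a ∈ A receives a script $w_a$. It lists the m-th ladder in the first ordering if $\tau^m_a=\sigma_a$, and in the second otherwise. Arcs of one track receive the same script. For a uniformly random seed, each $w_a$ is a uniformly random script.

The test contains one R-constraint for each candidate C. For every representative a = (u,v), put $h=h(w_a,C)$ and $\kappa=\sigma_a$. Choose the variables in the two coordinates of a so that

$$u=\mathrm{in}_\kappa(h),\qquad v=\begin{cases}\mathrm{out}_\kappa(h)&\text{if } a \text{ is direct},\\ \neg\,\mathrm{in}_{1-\kappa}(h)&\text{if } a \text{ is indirect}.\end{cases}$$

In types I and BI, this just places network variables in those coordinates. In type B, any required negation is supplied by a crisp disequality. All other coordinates receive fresh variables.

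Let k be the number of tests. For fixed Γ and c, it depends only on |E|.

**Additional clauses in type I.** For every ladder, all i < j, every answer b to $X_i$ with compatible answer b′ to $X_j$, and both signs κ, add the crisp clause

$$\neg\,\mathrm{in}_0(X_i,b)\ \lor\ \neg\,\mathrm{in}_1(X_i,b)\ \lor\ \neg\,\mathrm{out}_\kappa(X_j,b'). \tag{6}$$

The histories here have length one. Since L and M are constants, the whole construction takes polynomial time.

### 5.4 Correctness

**Lemma 14.** *If the Label Cover instance has value 1, some assignment has cost at most k.*

*Proof.* A satisfying labelling gives a *correct* answer λ(X) to each question X. If all answers in h are correct, set $\mathrm{in}_\kappa(h)=1$ and $\mathrm{out}_\kappa(h)=0$. Otherwise, let (X,b) be the first incorrect pair of h, and set both variables to $[b<_\kappa\lambda(X)]$.

This respects the series compositions. It also respects the final identifications, because the correct answers along a script form a candidate. In (6), the first two literals are both false only if $b=\lambda(X_i)$. Then $b'=\lambda(X_j)$, and the third literal is true. So all crisp constraints can be satisfied.

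Consider a test and a candidate C other than the correct one. Let m be the first ladder on which C is incorrect. Read that ladder in its first ordering. Set $d_1=0$ if the first incorrect answer is $<_1$-smaller than the correct one, and $d_1=1$ otherwise. Define $d_2$ in the same way from the second ordering.

A representative a, direct or indirect, has state $\sigma_a\oplus d_1$ if $\tau^m_a=\sigma_a$, and state $\sigma_a\oplus d_2$ otherwise. For $(d_1,d_2)=(0,0),(0,1),(1,0),(1,1)$, these states agree with $\sigma,\ \tau^m,\ \bar\tau^m,\ \bar\sigma$, respectively. All four vectors are realizable, so the fresh variables can be set to satisfy the constraint of C. Each test therefore has at most one violated constraint. ∎

**Lemma 15.** *If the Label Cover instance has value at most δ, every assignment has cost greater than ck.*

*Proof.* We may assume that the assignment satisfies all crisp constraints and gives the constants their intended values.

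*Strategies.* Call a history h *κ-cut* if $\mathrm{in}_\kappa(h)=1$ and $\mathrm{out}_\kappa(h)=0$. The empty history is κ-cut. Given a κ-cut history h and a next question X, answer with the $<_\kappa$-first b such that $\mathrm{out}_\kappa(h,X,b)=0$. Such an answer exists, and the extended history is again κ-cut. We call this *strategy κ*. Each of its answers depends only on the questions asked so far.

Following strategy κ along a script w produces a κ-cut history. Because of the final identifications, this history is $h(w,C_\kappa(w))$ for a candidate $C_\kappa(w)$. Call w *tight* if $C_0(w)=C_1(w)$, and let θ be the probability that a uniformly random script is tight.

*Violations within a track.* In a test, let the representative a *mark* the candidate $C_{\sigma_a}(w_a)$ if a is direct or $w_a$ is tight. In either case the constraint of that candidate has u = 1 and v = 0, so it is violated.

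In type B, each track marks exactly one candidate. In types I and BI, a track with a tight script also marks exactly one. If its script is not tight, it marks as many distinct candidates as it has direct representatives. This is because two direct representatives of one track are opposite, and so use different signs.

Sum these counts over the tracks of (R,A). The expectation over seeds is γ(A) in type B, and θγ(A) + (1−θ)α(A) in types I and BI.

*Coincidences between tracks.* Let a and a′ be representatives of different tracks. They are neither parallel nor opposite, so some m satisfies $\tau^m_a\oplus\tau^m_{a'}\ne\sigma_a\oplus\sigma_{a'}$. One of their scripts therefore uses the first ordering of ladder m, and the other uses the second.

Fix the first m−1 ladders and their orderings. The next questions in the two scripts are $X_i$ and $X_j$, for a uniform ladder and independent uniform indices i, j. The answers of strategies $\sigma_a$ and $\sigma_{a'}$ are functions of $X_i$ and of $X_j$, respectively. If a and a′ mark the same candidate, then i = j or these answers are compatible. By Lemma 13, this has probability at most ξ.

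There are fewer than r² pairs of representatives. Subtracting coincidences and averaging over all tests gives

$$\frac{\text{cost}}{k}\ \ge\ \begin{cases}\bar\gamma-r^2\xi&\text{in type B},\\ \theta\bar\gamma+(1-\theta)\bar\alpha-r^2\xi&\text{in types I and BI}.\end{cases} \tag{7}$$

For types B and BI, (4) and (5) show that this exceeds c.

*Tightness in type I.* Let H be the set of questions on which the two strategies agree when that question is asked first. Let f(X) be the answer of strategy 1 when X is asked first.

Suppose $X_i,X_j\in H$ lie on one ladder, with i < j. Put $b=f(X_i)$, and let b′ be the compatible answer to $X_j$. The first two literals of (6) are false, so $\mathrm{out}_\kappa(X_j,b')=0$ for both signs. By the definition of the strategies, $f(X_j)\le_\kappa b'$ in both orders. Hence $f(X_j)=b'$.

The Cauchy–Schwarz inequality and Lemma 13 now give

$$\Pr[X_i\in H]^2\ \le\ \Pr[X_i\in H\text{ and }X_j\in H]\ \le\ \xi$$

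for a uniform ladder and independent uniform i, j. The first question of a tight script lies in H, so $\theta\le\sqrt\xi$. By (7), (5) and (4), the cost again exceeds ck. ∎

*Proof of Theorem 1(2).* By Lemmas 14 and 15, a factor-c FPT-approximation for MinCSP(Γ) would distinguish the two cases of Theorem 4 in FPT time. ∎

## 6 Discussion

Under ETH, the best constant-factor FPT-approximation of every Boolean MinCSP can now be read off a finite set of profiles. For type BI, the answer is not in general the maximum of the answers for the individual relations, as Example 7 shows.

Our reduction runs in polynomial time and needs only PIH. It would therefore transfer W[1]-hardness of gap Label Cover to all the lower bounds in Theorem 1. On the algorithmic side, we have not tried to optimize the dependence on k. Can ratio ρ(Γ) be achieved in time $2^{O(k\log k)}n^{O(1)}$?

Two extensions are natural. For Boolean valued languages, moving a cut changes how a constraint is violated and hence what it costs, so Lemma 9(1) needs a replacement. For larger domains, one would need an analogue of Lemma 10 that does not rely on an implication graph. In both settings, we ask whether the optimal ratio is still the value of a finite game between mixtures of constraints and rounding rules.
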